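\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\bF}{\mathbb F}
\newcommand{\bE}{\mathbb E}
\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\lev}{lev}
\newenvironment{subproof}{\begin{proof}[Subproof]}{\end{proof}}

\begin{document}

\title[$I_s$-free triangle-free binary matroids]{The critical number of $I_s$-free triangle-free binary matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A simple binary matroid is $I_s$-free if it has no $s$-element independent flat. We show that the simple $I_s$-free and triangle-free binary matroids have critical number $O(s^4)$, which proves a conjecture of Bonamy, Kardo\v{s}, Kelly, Nelson and Postle. We also construct such matroids with critical number $s^{2-o(1)}$, so no linear bound holds.
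\end{abstract}

\maketitle

\section{Introduction}

We prove that a simple triangle-free binary matroid with large critical number has a polynomially large independent flat. Calling a matroid \emph{$I_s$-free} when it has no $s$-element independent flat, this settles the following conjecture of Bonamy, Kardo\v{s}, Kelly, Nelson and Postle.

\begin{conjecture}[\cite{bkknp}]\label{conj}
For every $s\ge1$, the critical number is bounded on the class of simple $I_s$-free and triangle-free binary matroids.
\end{conjecture}

This is a matroidal counterpart of the triangle-free case of the Gy\'arf\'as--Sumner Conjecture. It becomes false if the triangle is replaced by the Fano plane \cite{bkknp}. The cases $s\le3$ are easy, and Nelson and Nomoto \cite{nn4} proved the case $s=4$. In \cite{nn} they bounded the critical number for the smaller class of $I_{1,t}$-free triangle-free matroids, defined below. That proof uses arithmetic regularity and a Ramsey theorem, and its bound is at least of tower type. To our knowledge, Conjecture~\ref{conj} was open for every $s\ge5$.

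We follow the conventions of \cite{nn}. A \emph{matroid} is a pair $M=(E,G)$, where $G=\PG(n-1,2)$ and $E\subseteq G$. We identify $G$ with the nonzero vectors of $V=\bF_2^n$, and the \emph{flats} of $G$ with the subspaces of $V$. The \emph{critical number} $\chi(M)$ is the least codimension of a subspace disjoint from $E$. The matroid is \emph{triangle-free} if $(E+E)\cap E=\varnothing$, where $X+Y=\{x+y: x\in X,\,y\in Y\}$. For $0\le s\le t$, it is \emph{$I_{s,t}$-free} if no $t$-dimensional subspace meets $E$ in a linearly independent set of size exactly $s$. Thus $I_s$-free means $I_{s,s}$-free. All constants implied by $O(\cdot)$ are absolute. Our main result is the following.

\begin{theorem}\label{main}
If $s\ge1$ and $M$ is an $I_s$-free and triangle-free matroid, then $\chi(M)=O(s^4)$.
\end{theorem}

The hyperplane $x_{s+1}+\dots+x_{t+1}=0$ of $\bF_2^{t+1}$ contains exactly $s$ standard basis vectors. So every $I_{s,t}$-free matroid is $I_{t+1}$-free, and we obtain the next statement.

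\begin{corollary}\label{cor}
If $t\ge1$ and $0\le s\le t$, then the $I_{s,t}$-free and triangle-free matroids have critical number $O(t^4)$.
\end{corollary}

The case $s=1$ is the main theorem of \cite{nn} with a polynomial bound, and the cases $s\ge1$ prove Conjecture~1.2 of that paper. The case $s=0$ is a Ramsey theorem. It shows that, for some $n=O(t^4)$, every red-blue colouring of $\PG(n-1,2)$ has a red triangle or a blue $t$-dimensional flat. Hunter and Pohoata \cite{hp} proved this with $n=O(t^7)$.

One might hope for a linear bound in Theorem~\ref{main}. We show that there is none.

\begin{theorem}\label{lower}
For all sufficiently large $s$, there is an $I_s$-free and triangle-free matroid $M$ with
\[\chi(M)\ge s^2\exp\bigl(-O(\sqrt{\log s}\,\log\log s)\bigr).\]
\end{theorem}

The optimal exponent therefore lies between $2$ and $4$. We have not determined it.

The proof of Theorem~\ref{main} repeatedly finds a coset in which $E$ is dense, using the polynomial Freiman--Ruzsa theorem, and then passes to a subspace of small codimension. Excluding $I_s$ forces many of these cosets to be nearly nested. Excluding triangles bounds the depth of the nesting, through a key lemma of Kelley--Meka type.

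\section{Preliminaries}

Here we collect the tools that we need. Logarithms are to base $2$. The \emph{density} of a set $X\subseteq V$ is $|X|/|V|$. A \emph{coset} is a translate of a subspace, possibly the subspace itself. The key lemma, proved in the next section, is as follows.

\begin{lemma}\label{key}
Let $k,p\ge1$ be integers. Let $A\subseteq V$ have density $\alpha\ge2^{-k}$, and let $C\subseteq V$ have density at least $2^{-p}$. If $(A+A)\cap C=\varnothing$, then there are an integer $g\ge1$ and a subspace $H$ of codimension $O(gk^2p)$ such that $A$ has density at least $(3/2)^g\alpha$ in some coset of $H$.
\end{lemma}

Kelley and Meka \cite{km} obtained an increment by a constant factor in codimension $O(k^4p^4)$. Bloom and Sisask \cite{bs} reduced this to $O(k^4p^2)$, and their work underlies the bound in \cite{hp}. Either version would give Theorem~\ref{main} with a larger exponent.

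We use three results from additive combinatorics. They are the Balog--Szemer\'edi--Gowers theorem, the polynomial Freiman--Ruzsa theorem and Chang's lemma.

\begin{theorem}[see \cite{tv}]\label{bsg}
Let $K\ge2$, and suppose that $x_1+x_2=x_3+x_4$ has at least $|X|^3/K$ solutions in a nonempty set $X\subseteq V$. Then some $X'\subseteq X$ satisfies $|X'|\ge K^{-O(1)}|X|$ and $|X'+X'|\le K^{O(1)}|X'|$.
\end{theorem}

\begin{theorem}[\cite{ggmt}]\label{pfr}
If $X\subseteq V$ is nonempty and $|X+X|\le K|X|$, then $X$ is covered by at most $2K^{12}$ cosets of a subspace $H$ with $|H|\le|X|$.
\end{theorem}

\begin{theorem}[\cite{chang}]\label{chang}
Let $T\subseteq V$ have density $\tau>0$. The characters $\psi$ of $V$ with $|\bE_{t\in T}\psi(t)|\ge\frac12$ are all trivial on some subspace of codimension $O(\log(2/\tau))$.
\end{theorem}

The next observation allows us to remove many cosets at once.

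\begin{lemma}\label{avoid}
Given $N\ge1$ cosets of a subspace $W$, none equal to $W$, there is a subspace of codimension at most $1+\log N$ that is disjoint from all of them.
\end{lemma}

\begin{proof}
A random linear functional vanishing on $W$ equals $1$ on each of the cosets with probability $\frac12$. So some hyperplane misses at least half of them. Repeat with those that remain.
\end{proof}

For Theorem~\ref{lower} we need some standard facts (see \cite{ms}). The \emph{degree} of a set $A\subseteq\bF_2^n$ is the degree of its indicator function as a polynomial over $\bF_2$.

\begin{lemma}\label{facts}\
\begin{enumerate}[(i)]
\item A nonempty set of degree at most $d$ has density at least $2^{-d}$. It meets every coset of dimension greater than $d$ in an even number of points.
\item If $q$ is a power of $2$, then the set of vectors with Hamming weight divisible by $q$ has degree less than $q$.
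\item If $\psi$ is a nontrivial additive character of $(\bF_{2^N})^2$, then $\bigl|\sum_{a}\psi(a,a^3)\bigr|\le2^{N/2+1}$, where $a$ ranges over $\bF_{2^N}$.
\end{enumerate}
\end{lemma}

Part (ii) holds since, by Lucas's theorem, $\sum_{i<q}\binom wi$ is odd exactly when $q$ divides $w$. Part (iii) is a case of the Weil--Carlitz--Uchiyama bound.

\section{Density increments}

This section proves the key lemma. The positivity and sifting arguments come from Kelley and Meka \cite{km}, and the sampling argument from Croot and Sisask \cite{cs}. Chang's lemma is applied as by Sanders \cite{sanders}, in the $L^2$ form used by Hosseini, Kelley and Lovett \cite{hkl}. Raghavan \cite{rag} has sharpened the Kelley--Meka method by iterating the sifting step. Our saving comes from sampling in an extremal set, which is concentrated enough that $O(k)$ samples suffice.

For real functions on $V$, write $\langle f,f'\rangle=\bE_x f(x)f'(x)$ and $(f*f')(x)=\bE_yf(y)f'(x+y)$. For a character $\psi$, write $\widehat f(\psi)=\langle f,\psi\rangle$. If $X$ has density $\xi>0$, let $\mu_X=1_X/\xi$.

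\begin{lemma}\label{tensor}
Let $a,a',b,b'$ be independent, finitely supported random vectors in a real inner product space, with $a'$ distributed as $a$ and $b'$ as $b$. For each integer $j\ge0$,
\[\bE\langle a,a'\rangle^j\ge0\qquad\text{and}\qquad\bigl(\bE\langle a,b\rangle^j\bigr)^2\le\bE\langle a,a'\rangle^j\cdot\bE\langle b,b'\rangle^j.\]
\end{lemma}

\begin{proof}
Use $\bE\langle a,b\rangle^j=\langle\bE a^{\otimes j},\bE b^{\otimes j}\rangle$ and the Cauchy--Schwarz inequality.
\end{proof}

We restate the key lemma for convenience.

\begin{lemma}
Let $k,p\ge1$ be integers. Let $A\subseteq V$ have density $\alpha\ge2^{-k}$, and let $C\subseteq V$ have density at least $2^{-p}$. If $(A+A)\cap C=\varnothing$, then there are an integer $g\ge1$ and a subspace $H$ of codimension $O(gk^2p)$ such that $A$ has density at least $(3/2)^g\alpha$ in some coset of $H$.
\end{lemma}

\begin{proof}
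Put $D=10^6$, $q=2p$ and $\lambda=8D^2kq$. Let $F=\mu_A*\mu_A$, and let $u_x$ be the translate of $\mu_A$ by $x$, so that $F(x+y)=\langle u_x,u_y\rangle$. For nonempty $X\subseteq V$, define
\[m_j(X)=\bE_{x,y\in X}F(x+y)^j.\]
Choose a nonempty set $B$, of density $\beta$ say, for which $m_1(B)\beta^{1/\lambda}$ is as large as possible. Let $K=m_1(B)$.

\begin{claim}\label{sift}
If $X$ has density $\xi>0$ and $j\ge1$, then $m_j(X)^{1/j}\le K(\beta/\xi)^{1/\lambda}2^{kj/\lambda}$.
\end{claim}

\begin{subproof}
Let $i\ge0$. Let $Y$ be the intersection of $X$ with $i$ independent, uniformly random translates of $A$, and let $\eta$ be its density. Two points $x,y\in X$ both lie in $Y$ with probability $(\alpha^2F(x+y))^i$. Hence
\[\bE\eta=\xi\alpha^i,\qquad\bE\eta^2=\xi^2\alpha^{2i}m_i(X),\qquad\bE[\eta^2m_1(Y)]=\xi^2\alpha^{2i}m_{i+1}(X),\]
where $\eta^2m_1(Y)$ is read as $0$ if $Y$ is empty. The choice of $B$ gives $\eta^2m_1(Y)\le K\beta^{1/\lambda}\eta^{2-1/\lambda}$. By H\"older's inequality and $\bE\eta^2\ge(\bE\eta)^2$,
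\[\bE\eta^{2-1/\lambda}\le(\bE\eta^2)^{1-1/\lambda}(\bE\eta)^{1/\lambda}\le(\bE\eta^2)(\bE\eta)^{-1/\lambda}.\]
Thus $m_{i+1}(X)\le K(\beta/\xi)^{1/\lambda}\alpha^{-i/\lambda}m_i(X)$. Multiply these inequalities for $0\le i<j$.
\end{subproof}

\begin{claim}\label{large}
$K\beta^{1/\lambda}\ge1.8$. In particular, $K\ge1.8$ and $\log(1/\beta)\le\lambda\log K$.
\end{claim}

\begin{subproof}
Let $j=10p+1$. Since $F(x+y)-1=\langle u_x-1,u_y-1\rangle$, Lemma~\ref{tensor} gives $\bE(F-1)^j\ge0$. As $j$ is odd and $F=0$ on $C$, it follows that $\bE\max(F-1,0)^j\ge2^{-p}$. Now $F^2\ge4\max(F-1,0)$, so $m_{2j}(V)\ge4^j2^{-p}$. By \ref{sift} with $X=V$, we get $K\beta^{1/\lambda}\ge2^{1-p/(2j)-2kj/\lambda}\ge2^{0.9}>1.8$.
\end{subproof}

Let $\bar u=\bE_{b\in B}u_b$, and let $h(x)=\langle u_x,\bar u\rangle=\bE_{b\in B}F(x+b)$. Then $h\ge0$, and $\bE_{b\in B}h(b)=\langle\bar u,\bar u\rangle=K$.

\begin{claim}\label{flat}
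$h(b)\ge K(1-\frac1{2\lambda})$ for every $b\in B$.
\end{claim}

\begin{subproof}
This is clear if $|B|=1$. Otherwise let $X=B\setminus\{b\}$. By Cauchy--Schwarz and the choice of $B$, we have $\bE_{x\in X}h(x)\le(m_1(X)K)^{1/2}\le K(|B|/|X|)^{1/(2\lambda)}$. Therefore, by Bernoulli's inequality,
\[K|B|-h(b)\le K|B|\bigl(1-\tfrac1{|B|}\bigr)^{1-1/(2\lambda)}\le K|B|-K\bigl(1-\tfrac1{2\lambda}\bigr).\qedhere\]
\end{subproof}

We next show that $F(x+b)$ is concentrated about $h(x)$ for a random $b\in B$. Recall that $q$ is even, and define
\[Z(x)=\bigl(\bE_{b\in B}(F(x+b)-h(x))^q\bigr)^{1/q}.\]

\begin{claim}\label{tail}
For each $y>0$, the set $\{x:Z(x)\ge yK/500\}$ has density at most $\beta y^{-2\lambda}$.
\end{claim}

\begin{subproof}
For independent uniform $b,b'\in B$, let $\Gamma=\langle u_b-\bar u,u_{b'}-\bar u\rangle$. By \ref{flat},
\[K+\Gamma=F(b+b')+(K-h(b))+(K-h(b'))\le F(b+b')+K/\lambda.\]
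Let $r=Dq+1$, which is odd. All moments of $\Gamma$ are nonnegative by Lemma~\ref{tensor}. So the binomial theorem, Minkowski's inequality and \ref{sift} give
\[\tbinom rqK^{r-q}\,\bE\Gamma^q\le\bE(K+\Gamma)^r\le K^r\bigl(2^{kr/\lambda}+\tfrac1\lambda\bigr)^r\le K^r2^{2kr^2/\lambda}\le K^r2^q.\]
As $\binom rq\ge D^q$, we have $\bE\Gamma^q\le(2K/D)^q$.

Let $X$ be the set in the claim, and suppose that it has density $\xi>0$. Note that $F(x+b)-h(x)=\langle u_x,u_b-\bar u\rangle$. By Lemma~\ref{tensor}, \ref{sift} and $2^{kq/\lambda}\le2$,
\[\Bigl(\frac{yK}{500}\Bigr)^q\le\bE_{x\in X}Z(x)^q\le\bigl(m_q(X)\,\bE\Gamma^q\bigr)^{1/2}\le\Bigl(\frac{K(\beta/\xi)^{1/(2\lambda)}}{500}\Bigr)^q.\]
This rearranges to the claim.
\end{subproof}

Let $N=8\lambda/q+1$, an odd integer with $N=O(k)$. For $\mathbf b=(b_1,\dots,b_N)$, let $h_{\mathbf b}(x)$ be the median of $F(x+b_1),\dots,F(x+b_N)$. Call $\mathbf b\in B^N$ \emph{good} if the set of $x$ with $|h_{\mathbf b}(x)-h(x)|>K/100$ has density at most $\beta/100$.

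\begin{claim}\label{good}
At least half of the tuples in $B^N$ are good.
\end{claim}

\begin{subproof}
Fix $x$, and choose $\mathbf b\in B^N$ uniformly. Each $F(x+b_i)$ differs from $h(x)$ by more than $K/100$ with probability at most $(100Z(x)/K)^q$. If the median does so, then more than half of the terms do. This has probability at most
\[\min\bigl\{1,\,2^N(100Z(x)/K)^{qN/2}\bigr\}\le\min\bigl\{1,\,(200Z(x)/K)^{4\lambda}\bigr\}.\]
By \ref{tail}, the right side is at least $z\in(0,1]$ on a set of density at most $\beta(2/5)^{2\lambda}z^{-1/2}$. Integrating over $z$, its average over $x$ is at most $2\beta(2/5)^{2\lambda}\le\beta/200$. The claim follows from Markov's inequality.
\end{subproof}

Write $\mathbf b+t=(b_1+t,\dots,b_N+t)$. The good tuples have density at least $\beta^N/2$ in $V^N$. By averaging, there is a good $\mathbf b$ for which $T=\{t:\mathbf b+t\text{ is good}\}$ has density at least $\beta^N/2$.

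Let $t\in T$. Since $h_{\mathbf b+t}(x)=h_{\mathbf b}(x+t)$, we have $|h(x+t)-h(x)|\le K/50$ outside a set of density at most $\beta/50$. By \ref{flat} and $h\ge0$, it follows that $\bE_{x\in B}h(x+t)\ge0.98\cdot0.97K\ge0.95K$.

Put $\omega(\psi)=\widehat{\mu_A}(\psi)^2\widehat{\mu_B}(\psi)^2\ge0$. Then $\bE_{x\in B}h(x+t)=\sum_\psi\omega(\psi)\psi(t)$ and $\sum_\psi\omega(\psi)=K$. Averaging over $t\in T$ gives
\[\sum_\psi\omega(\psi)\bigl(1-\widehat{\mu_T}(\psi)\bigr)\le0.05K.\]
So the characters with $\widehat{\mu_T}(\psi)\ge\frac12$ have total $\omega$-weight at least $0.9K$. By Theorem~\ref{chang} and \ref{large}, they are trivial on a subspace $H$ of codimension $O(N\lambda\log K)=O(k^2p\log K)$. Since $\mu_A*\mu_H$ is nonnegative with mean $1$,
\[\max_x(\mu_A*\mu_H)(x)\ge\bE(\mu_A*\mu_H)^2=\sum_{\psi|_H=1}\widehat{\mu_A}(\psi)^2\ge0.9K>\tfrac32.\]
Thus $A$ has density at least $0.9K\alpha$ in a coset of $H$. Take $g=\lfloor\log_{3/2}(0.9K)\rfloor$, and note that $\log K=O(g)$.
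\end{proof}

Iterating the lemma shows that, if $A$ has density at least $2^{-k}$, then $A+A$ contains all but a $2^{-p}$-fraction of a subspace of codimension $O(k^3p)$. The corresponding bound in \cite{bs} is $O(k^5p^2)$. For constant $p$, this recovers the cubic bound of \cite{fei,hkl} for subspaces of $A+A+A+A$.

\section{Free sequences and stable sets}

Fix a matroid $M=(E,G)$, and let $E_0=E\cup\{0\}$. A sequence of elements of $E$ is \emph{free} if no sum of two or more of its terms lies in $E_0$. The terms of a free sequence are linearly independent, and their span contains no other element of $E$. So an $I_s$-free matroid has no free sequence of length $s$. When free sequences are not too common, we can find a subspace in which $E$ is dense.

\begin{lemma}\label{dense}
There is an integer $c\ge1$ with the following property. Let $U$ be a subspace meeting $E$, and let $r\ge2$. If a sequence of $r$ independent uniform elements of $E\cap U$ is free with probability at most $\frac12$, then some subspace $U'\subseteq U$ satisfies
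\[|E\cap U'|^2/|U'|\ge2^{-cr}|E\cap U|.\]
In particular, $E$ has density at least $2^{-cr}$ in $U'$.
\end{lemma}

\begin{proof}
Let $X=E\cap U$ and $X_0=X\cup\{0\}$. For some fixed set of at least two positions, the sum of the terms in those positions lies in $X_0$ with probability at least $2^{-r-1}$. Fixing all but two of these terms, we find $z$ such that $x+y\in z+X_0$ for at least $2^{-r-1}|X|^2$ pairs $(x,y)\in X^2$. By Cauchy--Schwarz, $x_1+x_2=x_3+x_4$ has at least $2^{-2r-2}|X|^4/|X_0|\ge2^{-2r-3}|X|^3$ solutions in $X$.

Theorems~\ref{bsg} and~\ref{pfr}, applied in $U$, give a coset of size at most $|X|$ containing at least $2^{-O(r)}|X|$ elements of $X$. Its span $U'$ has size at most $2|X|$, and so has the required property.
\end{proof}

Call a set $A$ \emph{stable} if $(A+A)\cap E=\varnothing$. For a subspace $W$, let $\alpha(W)$ be the largest density in $W$ of a stable subset of $W$, and put
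\[\ell(W)=\lfloor\log_{3/2}\alpha(W)\rfloor\le0.\]

\begin{lemma}\label{stable}
Let $W$ be a subspace.
\begin{enumerate}[(i)]
\item If $W'$ is a subspace of $W$, then $\ell(W')\ge\ell(W)$.
\item Suppose that $M$ is triangle-free and that $E$ has density at least $2^{-d}$ in $W$, where $d\ge1$ is an integer. Then $\ell(W)\ge-2d$. Moreover, for some integer $g\ge1$, there is a subspace $W^*$ of codimension $O(gd^3)$ in $W$ with $\ell(W^*)\ge\ell(W)+g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Subsets and translates of stable sets are stable, so (i) follows by averaging over the cosets of $W'$. In (ii), the set $E\cap W$ is stable, so $\alpha(W)\ge2^{-d}\ge(3/2)^{-2d}$. Now apply Lemma~\ref{key} in $W$, with $k=p=d$, with $A$ a largest stable subset of $W$, and with $C=E\cap W$.
\end{proof}

\section{Proof of the Main Theorem}

We can now prove Theorem~\ref{main}, which we restate.

\begin{theorem}
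If $s\ge1$ and $M=(E,G)$ is an $I_s$-free and triangle-free matroid, then $\chi(M)=O(s^4)$.
\end{theorem}

\begin{proof}
If $s=1$ then $E$ is empty, so assume that $s\ge2$. Let $c$ be given by Lemma~\ref{dense}, and put $\theta=2^{-2s-1}$ and $\kappa=4s+4$. For a coset $C$ of a subspace $W$ with $E\cap C\ne\varnothing$, define its \emph{level} and its \emph{score} by
\[\lev(C)=\begin{cases}2\ell(W)+1&\text{if }C=W,\\2\ell(W)&\text{otherwise,}\end{cases}\qquad\Phi(C)=\log\frac{|E\cap C|^2}{|C|}+\kappa\lev(C).\]

We construct subspaces $V=V_1\supseteq V_2\supseteq\cdots$, stopping when one is disjoint from $E$. Suppose that $V_j$ meets $E$. Among the cosets contained in $V_j$ that meet $E$, let $C_j$ have the largest score. Let $W_j$ be the subspace of which it is a translate, and let $X_j=E\cap C_j$. Call the index $j$ \emph{linear} if $C_j=W_j$, and \emph{affine} otherwise.

\begin{claim}\label{best}
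No coset $C\subseteq V_j$ satisfies $|E\cap C|\ge\theta|X_j|$, $|C|\le2|C_j|$ and $\lev(C)>\lev(C_j)$.
\end{claim}

\begin{subproof}
Such a coset would have $\Phi(C)-\Phi(C_j)\ge2\log\theta-1+\kappa>0$.
\end{subproof}

\begin{claim}\label{range}
$\ell(W_j)\ge-3cs$ and $|X_j|\ge2^{-O(s^2)}|E\cap V_j|$.
\end{claim}

\begin{subproof}
Apply Lemma~\ref{dense} with $U=V_j$ and $r=s$. The resulting subspace $U'$ has level at least $-4cs$ by Lemma~\ref{stable}(ii). Hence
\[\log|X_j|+\kappa\lev(C_j)\ge\Phi(C_j)\ge\Phi(U')\ge\log|E\cap V_j|-cs-4cs\kappa.\]
Since $|X_j|\le|E\cap V_j|$, this gives $\lev(C_j)\ge-5cs$, and the first assertion follows. Since $\lev(C_j)\le1$, it also gives the second.
\end{subproof}

If $j$ is affine, put $r_j=1$ and $W_j^*=W_j$. If $j$ is linear, let $r_j$ be the largest $r$ such that a sequence of $r$ independent uniform elements of $X_j$ is free with probability greater than $\frac12$. Then $1\le r_j<s$. Lemma~\ref{dense}, with $U=W_j$ and $r=r_j+1$, gives a subspace $U'\subseteq W_j$, whose level is at least $\lev(C_j)$ by Lemma~\ref{stable}(i). As $\Phi(C_j)\ge\Phi(U')$, we have $|X_j|/|W_j|\ge2^{-2cr_j}$. So Lemma~\ref{stable}(ii) gives an integer $g_j\ge1$ and a subspace $W_j^*$ of codimension $O(g_jr_j^3)$ in $W_j$, with $\ell(W_j^*)\ge\ell(W_j)+g_j$.

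Now let $V_{j+1}$ be a largest subspace of $V_j$ with the following properties.
\begin{enumerate}[(a)]
\item $V_{j+1}\cap W_j\subseteq W_j^*$.
\item If $w\in V_{j+1}$ and $w+C_j$ contains at least $\theta|X_j|$ elements of $E_0\cap V_j$, then $w\in W_j$.
\item Whenever $j$ is affine and $i<j$ has $\lev(C_i)=\lev(C_j)$, the following holds: if $y\in V_{j+1}$ and $y+W_i$ contains at least $\theta|X_j|$ elements of $X_j$, then $y\in W_i$.
\end{enumerate}
Property (a) can be achieved in codimension $\dim W_j-\dim W_j^*$. Property (b) excludes at most $2|E\cap V_j|/(\theta|X_j|)$ cosets of $W_j$, none equal to $W_j$. By \ref{range} and Lemma~\ref{avoid}, it can be achieved in codimension $O(s^2)$. Likewise, (c) excludes at most $1/\theta$ cosets of $W_i$, so it costs codimension $O(s)$ for each relevant $i$.

The next claim is the main use of $I_s$-freeness.

\begin{claim}\label{nest}
Let $I$ be a set of indices with $\sum_{i\in I}r_i\ge s$. Then there are $i<j$ in $I$ and $y\in V_j$ such that $y+W_i^*$ contains at least $\theta|X_j|$ elements of $X_j$. If $j$ is affine, then $y$ can be taken in $V_{j+1}$.
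\end{claim}

\begin{subproof}
Form a random sequence of length $s$ with independent terms. It consists of a block of at most $r_i$ uniform elements of $X_i$ for each $i\in I$. At most $s$ blocks are nonempty, so with probability at least $2^{-s}$ every block is free. The whole sequence is never free. Hence there is a fixed set $J$ of positions, meeting at least two blocks, whose terms have their sum in $E_0$ with probability at least $2^{-2s}=2\theta$.

Let $i<j$ index the first two blocks that $J$ meets. Choose one position of $J$ in each of these blocks, and fix all other terms so that the probability is still at least $2\theta$. Let $z$ be the sum of the fixed terms of $J$ in block $i$, and let $y$ be the sum of the remaining fixed terms of $J$. Then $z\in W_i$, because either $i$ is linear or $z=0$. Also $y\in V_j$, and $y\in V_{j+1}$ if $j$ is affine.

At least $2\theta|X_i||X_j|$ pairs $(x,x')\in X_i\times X_j$ satisfy $x+z+x'+y\in E_0$. So at least $\theta|X_j|$ elements $x'$ each belong to at least $\theta|X_i|$ of these pairs. For such an $x'$, put $w=x'+y$. Then $w\in V_j\subseteq V_{i+1}$, and $w+C_i$ contains at least $\theta|X_i|$ elements of $E_0\cap V_i$. Properties (b) and (a) at step $i$ give $w\in W_i^*$, that is, $x'\in y+W_i^*$.
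\end{subproof}

\begin{claim}\label{affine}
Fewer than $s$ affine indices have any given level.
\end{claim}

\begin{subproof}
Otherwise, \ref{nest} gives affine indices $i<j$ of equal level and $y\in V_{j+1}$ such that $y+W_i$ contains at least $\theta|X_j|$ elements of $X_j$. By (c), $y\in W_i$. Let $U$ be the intersection of $W_i$ with the span of $C_j$. Then $U\subseteq V_j$, $|U|\le2|C_j|$ and $|E\cap U|\ge\theta|X_j|$. As $U$ is a subspace of $W_i$, we have $\lev(U)\ge2\ell(W_i)+1>\lev(C_j)$. This contradicts \ref{best}.
\end{subproof}

\begin{claim}\label{linear}
For each integer $l$, the sum of $r_j$ over the linear indices $j$ with $\ell(W_j)\le l<\ell(W_j)+g_j$ is less than $s$.
\end{claim}

\begin{subproof}
Otherwise, \ref{nest} gives two such indices $i<j$ and a vector $y$ for which $C=W_j\cap(y+W_i^*)$ contains at least $\theta|X_j|$ elements of $E$. The set $C$ is a coset of a subspace of $W_i^*$. So $\lev(C)\ge2\ell(W_i^*)\ge2l+2>\lev(C_j)$, again contradicting \ref{best}.
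\end{subproof}

By \ref{range} and \ref{affine}, there are $O(s^2)$ affine indices. Each linear index $j$ has $-3cs\le\ell(W_j)$ and $\ell(W_j)+g_j\le0$. Summing \ref{linear} over $-3cs\le l<0$ therefore gives
\[\sum_{j\text{ linear}}g_jr_j\le3cs^2.\]
In particular, the construction stops after $O(s^2)$ steps, at a subspace disjoint from $E$.

It remains to add up the codimensions. Property (a) contributes $\sum O(g_jr_j^3)=O(s^4)$, since $r_j<s$. Property (b) contributes $O(s^2)$ per step. By \ref{affine}, so does (c). Hence $\chi(M)=O(s^4)$.
\end{proof}

\section{The lower bound}

The construction for Theorem~\ref{lower} stacks many copies of one matroid, which has large critical number and also a stable set of very small degree. This matroid adapts the index coding construction of Lubetzky and Stav \cite{ls}, which is in the style of the Frankl--Wilson Ramsey graphs. We use integers modulo a power of $2$ in place of their second field, as this keeps the degree over $\bF_2$ small.

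\begin{lemma}\label{base}
Let $w\ge4$ and $m=2^w$. There are a positive integer $d\le\exp(O(\sqrt w\log w))$ and sets $A,B\subseteq\bF_2^m$ such that
\begin{enumerate}[(i)]
\item $A$ is nonempty and has degree at most $d$,
\item $(A+A)\cap B=\varnothing$, and
\item every subspace of codimension less than $m/d$ meets $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b$ be a power of $2$ with $\sqrt w\le b<2\sqrt w$, and let $q=(2b)^b$. Let $\mathcal S$ be the collection of subsets of $[w]$ of size at most $b$. Put $d=q|\mathcal S|\le(2b(w+1))^b$. Identify $\bF_2^m$ with the set of all families of subsets of $[w]$, added by symmetric difference.

Let $A$ consist of the families $\mathcal Y$ such that, for each $S\in\mathcal S$, the number of members of $\mathcal Y$ containing $S$ is divisible by $q$. Let $B$ consist of the families $\mathcal X$ having a member $u$ such that $b$ divides $|u\triangle v|$ for all $v\in\mathcal X$. The empty family lies in $A$, so (i) follows from Lemma~\ref{facts}(ii).

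For (ii), suppose that $\mathcal Y,\mathcal Y'\in A$ and that $\mathcal X=\mathcal Y\triangle\mathcal Y'$ lies in $B$, with witness $u$. The function
\[f(v)=\prod_{i=1}^b\bigl(|u\triangle v|-ib\bigr)\]
is an integer polynomial of degree at most $b$ in the indicator vector of $v$. So its sums over $\mathcal Y$ and over $\mathcal Y'$ are both divisible by $q$. Since $w\le b^2$, it vanishes on $\mathcal X\setminus\{u\}$, so the two sums differ by $\pm f(u)=\pm b!\,b^b$. This is a contradiction, as $2^b$ does not divide $b!$.

For (iii), let $W$ be a subspace of codimension $e$ that is disjoint from $B$. Let $\phi_v$ be the image of the family $\{v\}$ in $\bF_2^m/W$. For each $u\subseteq[w]$, the vector $\phi_u$ is not in the span of the $\phi_v$ for which $v\ne u$ and $b$ divides $|u\triangle v|$. Choose a linear functional $\psi_u$ that is $1$ on $\phi_u$ and $0$ on these $\phi_v$. The matrix $P=(\psi_u(\phi_v))_{u,v}$ has rank at most $e$.

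Let $P'$ be the matrix over $\bF_2$ whose $(u,v)$-entry is $1$ exactly when $b$ divides $|u\triangle v|$. By Lemma~\ref{facts}(ii), each row of $P'$ is a polynomial of degree less than $b$ in $v$, so $P'$ has rank at most $|\mathcal S|$. The entrywise product of $P$ and $P'$ is the $m\times m$ identity matrix. Hence $m\le e|\mathcal S|\le ed$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Let $m=2^w$ be the largest power of $2$ with $10m+2\le s$. Take $d,A,B$ from Lemma~\ref{base}, and let $L=\lfloor m/d\rfloor$. It suffices to construct an $I_{10m+2}$-free and triangle-free matroid with critical number at least $L^2$.

Let $X=\bF_2^m$ and $Z=(\bF_{2^{4m}})^2$, and let $T=\{(a,a^3):a\ne0\}\subseteq Z$. No three elements of $T$ sum to zero, since $a_1+a_2+a_3=0$ implies $a_1^3+a_2^3+a_3^3=a_1a_2a_3$. Expanding the indicator of a coset in characters and using Lemma~\ref{facts}(iii), every coset of codimension at most $m$ in $Z$ contains at least $2^{3m}-2^{2m+1}-1\ge2^{3m-1}$ elements of $T$.

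Start with $V_0=A_0=\{0\}$ and $R_0=\varnothing$. For $1\le j\le L$, let
\[V_j=V_{j-1}\times X\times Z,\qquad A_j=A_{j-1}\times A\times Z,\]
and regard $V_{j-1}$ as a subspace of $V_j$. For a function $f_j:T\to V_{j-1}$ chosen below, let
\[R_j=R_{j-1}\cup\{(y,x,z):x\in B,\ z\in T,\ y+f_j(z)\in A_{j-1}\}.\]
Let $M_j$ be the matroid with ground set $R_j$ in $V_j$. Each $A_j$ has degree at most $jd\le m$, and so has density at least $2^{-m}$. By induction and Lemma~\ref{base}(ii), $(A_j+A_j)\cap R_j=\varnothing$.

\smallskip\noindent\emph{Each $M_j$ is triangle-free.} By induction, a triangle in $R_j$ has an element outside $V_{j-1}$. Its three $Z$-coordinates sum to zero, so they are $z,z,0$ for some $z\in T$. The third element then lies in both $R_{j-1}$ and $A_{j-1}+A_{j-1}$, which is impossible.

\smallskip\noindent\emph{The functions can be chosen so that $\chi(M_j)\ge jL$.} Suppose that $\chi(M_{j-1})\ge(j-1)L$, and choose the values of $f_j$ independently and uniformly. Let $W$ be a subspace of $V_j$ of codimension less than $jL$ that is disjoint from $R_{j-1}$. Then $W\cap V_{j-1}$ has codimension at least $(j-1)L$ in $V_{j-1}$. So the projection $W'$ of $W$ to $X\times Z$ has codimension less than $L$.

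By Lemma~\ref{base}(iii), there is $x\in B$ for which $\{z:(x,z)\in W'\}$ is nonempty. This set is a coset of codimension less than $L$ in $Z$, so it contains at least $2^{3m-1}$ elements $z$ of $T$. For each of them, choose $y_z$ with $(y_z,x,z)\in W$. These vectors lie in $R_j$ independently, each with probability at least $2^{-m}$. So $W$ is disjoint from $R_j$ with probability at most $\exp(-2^{2m-1})$. As $\dim V_j\le9m^2$, there are at most $2^{81m^4}$ choices for $W$. For large $m$, some $f_j$ therefore works for all of them.

\smallskip\noindent\emph{The matroid $M_L$ is $I_{10m+2}$-free.} Suppose that a subspace $U$ meets $R_L$ exactly in a basis $e_1,\dots,e_{10m+2}$ of $U$. Let $j$ be least with $U\subseteq V_j$. We may assume that $e_1\notin V_{j-1}$, so $e_1=(y,x,z)$ with $x\in B$ and $z\in T$. Let $U'$ be the intersection of $V_{j-1}$ with the span of $e_2,\dots,e_{10m+2}$. Since $V_{j-1}$ has codimension $9m$ in $V_j$, we have $\dim U'>m$.

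The coset $e_1+U'$ meets $R_L$ only in $e_1$. Equivalently, the coset $y+f_j(z)+U'$ meets $A_{j-1}$ in exactly one point. This contradicts Lemma~\ref{facts}(i), and completes the proof.
\end{proof}

\end{document}
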